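\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theo}[Lemma]{Theorem}
\newtheorem{Pro}[Lemma]{Proposition}
\newtheorem{Theoreme}{Theorem}
\theoremstyle{definition}
\newtheorem{Def}[Lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\df}{\operatorname{def}}

\title{Strong property (T), Baum--Connes morphism with coefficients and small cancellation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct infinite finitely generated groups which have Lafforgue's strong property (T) and satisfy the Baum--Connes conjecture with arbitrary coefficients. Strong property (T) rules out the homotopies of non-unitary representations by which this conjecture has been proved for Kazhdan groups. Our groups are torsion-free, have property A, and are limits of hyperbolic groups. The proof lifts each $K$-theory class to one of these hyperbolic groups and carries a null-homotopy back by means of a comparison of reduced norms.
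\end{abstract}

\noindent\textit{2020 MSC.} 19K35, 46L80, 22D55, 20F06.

\noindent\textit{Keywords and phrases:} Non-unitary representations, strong property (T), Baum--Connes conjecture, graphical small cancellation.

\section*{Introduction}

Let $G$ be a countable group. The Baum--Connes conjecture with coefficients \cite{BCH} says that
$$\mu_r^A:K^{\mathrm{top}}_*(G,A)\to K_*(A\rtimes_rG)$$
is bijective for every separable $G$-$C^*$-algebra $A$. It holds for a-T-menable groups \cite{HK}, where Kasparov's element $\gamma$ can be joined to $1$ through unitary representations. For an infinite group with property (T) this is impossible, and one has to use non-unitary representations. Without coefficients, Lafforgue did so with Banach representations and unconditional completions \cite{Laf02}. Gomez Aparicio extended that method to the group algebras twisted by a finite dimensional non-unitary representation \cite{GA}. With coefficients, Lafforgue proved the conjecture for hyperbolic groups, using Hilbert representations of arbitrarily small exponential growth \cite{Laf12}.

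Lafforgue also found the limit of these methods. A group with \emph{strong property (T)} has its trivial representation isolated among the Hilbert representations of small exponential growth, so the required homotopies do not exist \cite{Laf08,Laf10}. Higher rank simple Lie groups and their lattices have this property \cite{Laf08,dlS19}. The introduction of \cite{Laf12} distinguishes three cases:
\begin{itemize}
\item a-T-menable groups, for which the conjecture with coefficients is known;
\item groups which may have property (T) but not strong property (T), such as hyperbolic groups;
\item groups with strong property (T), for which it describes the conjecture with coefficients as completely open.
\end{itemize}
The third case is the motivation for twisted group algebras and for the use of Bost's Oka principle, see \cite[Section 6.4]{GJV}. The relatively hyperbolic groups treated recently in \cite{NP} still belong to the first two cases, by \cite{Laj}. To our knowledge, the conjecture with coefficients has not been proved for any infinite group with strong property (T). We prove the following theorem.

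\begin{Theoreme}\label{main}
There is an infinite torsion-free group $G$, generated by three elements, such that:
\begin{enumerate}
\item $G$ has strong property (T);
\item $\mu_r^A$ is an isomorphism for every separable $G$-$C^*$-algebra $A$;
\item $G$ has property A.
\end{enumerate}
There are continuum many pairwise non-isomorphic such groups.
\end{Theoreme}

Thus strong property (T) is compatible with the conjecture. Our groups are infinitely presented, and this is essential to the proof. We do not settle the case of higher rank lattices.

The group $G$ is the limit of a sequence of surjections $G_0\to G_1\to\cdots$ between hyperbolic groups. A class in $K_1(A\rtimes_rG)$ has a finitely supported representative, which we lift to some $G_n$. There we apply Lafforgue's theorem. The representations used in its proof need not descend to $G$, and we do not ask them to. We only bring back the resulting path of invertible elements, whose support is bounded in advance. This gives the second theorem of the article. In its statement, $\overline T$ is the image of $T$ in the quotient, and the norms are those of the reduced crossed products.

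\begin{Theoreme}\label{tower}
Let $G_0\to G_1\to\cdots$ be surjections of torsion-free groups with a common finite generating set, and let $G$ be their limit. Suppose that each $G_n$ has finite asymptotic dimension and satisfies the Baum--Connes conjecture with coefficients. There are integers $\rho_n,R_n$, depending only on $G_0,\dots,G_n$, with the following property. Assume that for every $n$:
\begin{enumerate}
\item $G_n\to G$ is injective on the ball of radius $\rho_n$;
\item for every $G_{n+1}$-$C^*$-algebra $A$ and every $T\in C_c(G_n,A)$ supported in the ball of radius $R_n$,
$$\|\overline T\|_{A\rtimes_rG_{n+1}}\leq(1+2^{-n-2})\,\|T\|_{A\rtimes_rG_n}.$$
\end{enumerate}
Then $G$ satisfies the Baum--Connes conjecture with coefficients and has property A.
\end{Theoreme}

Condition 2 is the delicate one. The usual way to make a small cancellation group rigid is to take expanders of bounded degree as relators \cite{Gro,OW}. Infinitely many such relators produce counterexamples to the conjecture with coefficients \cite{HLS}; the conjecture without coefficients is now reported to fail as well \cite{OAI}. We use instead graphs of degree $q\to\infty$ whose edges have length comparable to $\log q$. At the scale $\log q$, such a graph gives an exponentially small bound for an average of any Hilbert representation, and this yields strong property (T). At much smaller scales it can be cut open along its long edges, and this yields condition 2.

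Several ideas come from earlier work. Finn-Sell lifted $K$-theory classes along lacunary sequences of hyperbolic groups in order to study the conjecture without coefficients \cite{FS}; see also \cite{AF}. The product argument of Lemma \ref{uniform} is that of Oyono-Oyono and Yu \cite{OY}, and Lemma \ref{local} is the operator norm localization of \cite{CTWY}. The estimate of Proposition \ref{average} follows the pattern of Lafforgue's estimates for $SL_3$ \cite{Laf08}, with a random signing as in \cite{BL}. The passage from it to a Kazhdan projection is in the spirit of \cite{dlSloc}. Step 2 of Proposition \ref{cut} adapts the usual covers of hyperbolic groups \cite{Roe}, which Sledd used for classical small cancellation groups \cite{Sle}.

\section{Recollections and notation}

Every group below comes with a finite generating set. We write $|g|$ for the word length and $d$ for the left invariant word metric. The \emph{radius} of $T\in C_c(G,A)$ is the largest length of an element of its support. If $A$ is faithfully represented on $\mathcal H$ and $\alpha$ denotes the action, the reduced norm $\|T\|$ is the norm of the operator
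\begin{equation}\label{reg}
(T\xi)(y)=\sum_g\alpha_y(T_g)\,\xi(yg)\qquad\text{on }\ell^2(G,\mathcal H).
\end{equation}
For $Y\subset G$, we write $\chi_Y$ for the projection onto $\ell^2(Y,\mathcal H)$. We use the conjecture in the following form \cite{MN}.

\begin{Pro}\label{MN}
A torsion-free countable group $G$ satisfies the Baum--Connes conjecture with coefficients if and only if $K_*(A\rtimes_rG)=0$ for every separable $G$-$C^*$-algebra $A$ with $K_*(A)=0$.
\end{Pro}

For $s>0$ and $C\geq1$, let $\mathcal R_{s,C}$ be the class of representations $\pi$ of $G$ on Hilbert spaces with $\|\pi(g)\|\leq Ce^{s|g|}$. Let $\mathcal C_{s,C}(G)$ be the completion of $\CC G$ for the norm $\sup_{\pi\in\mathcal R_{s,C}}\|\pi(f)\|$. The usual involution of $\CC G$ is isometric for this norm.

\begin{Def}[\cite{Laf08}]
The group $G$ has \emph{strong property (T)} if there is $s>0$ such that, for every $C$, the algebra $\mathcal C_{s,C}(G)$ contains a real self-adjoint idempotent $p$ for which the image of $\pi(p)$ is the space of invariant vectors, for every $\pi\in\mathcal R_{s,C}$.
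\end{Def}

It is enough to consider the word length here, since every length function is bounded by a multiple of it.

We now recall graphical small cancellation. Let $\Theta$ be a graph whose oriented edges are labelled by the generators of a free group $F$. Assume that the labelling is \emph{reduced}, that is, paths without backtracking have reduced labels. A \emph{piece} is a path without backtracking whose label is also read along a different path of $\Theta$. The condition $C'(1/20)$ says that a piece lying on a simple cycle of length $P$ has length less than $P/20$. Let $G(\Theta)$ be the quotient of $F$ by the labels of the closed paths, and let $X$ be its Cayley graph. Under $C'(1/20)$ the following facts hold.
\begin{itemize}
\item[(F1)] The group $G(\Theta)$ is torsion-free, and it is hyperbolic if $\Theta$ is finite \cite{Gru}.
\item[(F2)] Every label preserving map from a component of $\Theta$ to $X$ is an isometric embedding with convex image \cite{GS}. We call these embedded components \emph{relators}. A path common to two distinct relators is a piece.
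\item[(F3)] Every closed path in $X$ bounds a disc diagram in which the boundary of each face is a simple cycle of a relator, and faces sharing an edge belong to distinct relators \cite{Gru}.
\item[(F4)] Such a diagram is a vertex, or a single face, or a ladder with a spur or a shell at each of its two ends, or else it has at least three spurs and shells \cite{MW}.
\end{itemize}
A \emph{spur} is a vertex of degree one. A \emph{shell} is a face bounded by at most three pieces and by a subpath of the boundary of the diagram, called its outer path. The outer path is longer than $17/20$ of the perimeter of the face. A \emph{ladder} is a linear chain of faces and edges. Two consecutive faces in it meet in a vertex or in a piece, which we call a \emph{rung}.

\begin{Lemma}\label{bigon}
Two geodesics $\gamma,\gamma'$ with the same endpoints in the metric graph $X$ bound a ladder (possibly reduced to one face), and they coincide outside its faces. A face of perimeter $P$ is bounded by at most two rungs, one side on $\gamma$ and one side on $\gamma'$. Each side has length between $2P/5$ and $P/2$.
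\end{Lemma}

\begin{proof}
A geodesic arc on the boundary of a face has length at most $P/2$. So every spur is one of the two endpoints, and every shell contains one of them in the interior of its outer path. By (F4) the diagram is a ladder with these two points at its ends. Each side then has length at least $P-P/2-2P/20$.
\end{proof}

\begin{Lemma}\label{gate}
Let $\Gamma\subset X$ be a relator. Let $\gamma,\gamma'$ be geodesics issued from a vertex $o$ and meeting $\Gamma$ only at their endpoints $u,u'$. Then $u=u'$, or $u$ and $u'$ are joined by a piece of $\Gamma$.
\end{Lemma}

\begin{proof}
Suppose $u\neq u'$. Choose a path $\sigma$ in $\Gamma$ from $u$ to $u'$ and a diagram as in (F3) for $\gamma\sigma\gamma'^{-1}$. Choose them with as few faces as possible, and then with $\sigma$ as short as possible. A face with an edge on $\sigma$ does not belong to $\Gamma$, for otherwise we could push $\sigma$ across it. So every arc common to a face and to $\sigma$ is a piece. In particular we are done if the diagram is a single face.

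Otherwise, note that the only possible spur is $o$. By (F4) there is a shell whose outer path does not contain $o$ in its interior. This outer path is longer than $P/2+P/20$, so it contains edges of both $\gamma$ and $\gamma'$. Hence it contains $\sigma$, and $\sigma$ is a piece.
\end{proof}

\section{The Baum--Connes morphism for a sequence of quotients}

\subsection{Two uniform statements}

\begin{Lemma}\label{local}
Let $H$ have finite asymptotic dimension and let $r\geq1$. There is $\rho=\rho(H,r)$ such that, for every $H$-$C^*$-algebra $A$ and every $T\in C_c(H,A)$ of radius at most $r$,
$$\|T\|\leq2\sup_B\|\chi_BT\chi_B\|,$$
where $B$ runs over the balls of radius $\rho$.
\end{Lemma}

\begin{proof}
Let $N$ be the asymptotic dimension, and choose $m$ with $N+1\leq2^{2m}$. Partition $H$ into $N+1$ sets, each of which is a union of subsets $U$ of diameter at most some $D$, at mutual distances greater than $4mr$. Put $\rho=D+2mr$ and $S=(T^*T)^m$.

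For each of the $N+1$ sets $Y$, the operator $\chi_YS$ is the orthogonal sum of the operators $\chi_US$. Moreover $\chi_US=\chi_U(T_B^*T_B)^m$, where $T_B=\chi_BT\chi_B$ and $B$ is a ball of radius $\rho$ centred in $U$. Therefore $\|T\|^{2m}=\|S\|\leq(N+1)\sup_B\|T_B\|^{2m}$.
\end{proof}

For $u$ in a unital $C^*$-algebra, put $\df(u)=\max(\|u^*u-1\|,\|uu^*-1\|)$. If $\df(u)<1$, then $u$ is invertible. We write $\KK$ for the compact operators, with the trivial action.

\begin{Lemma}\label{uniform}
Let $H$ be torsion-free and satisfy the Baum--Connes conjecture with coefficients. For every $r$ there is $R=R(H,r)$ with the following property. Let $A$ be an $H$-$C^*$-algebra with $K_*(A)=0$, and let $u\in1+C_c(H,A\otimes\KK)$ have radius at most $r$ and $\df(u)\leq1/4$. Then, for some $l$, there is a piecewise linear path $(u_\theta)$ from $u\oplus1$ to $1$ in $1+C_c(H,M_l(A\otimes\KK))$, such that every $u_\theta$ has radius at most $R$ and $\df(u_\theta)\leq1/2$.
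\end{Lemma}

\begin{proof}
Otherwise, for each integer $i$ there is a pair $(A_i,u_i)$ for which $R=i$ fails. Put $D=\prod_i(A_i\otimes\KK)$. The factors are stable, so $K_*(D)=\prod_iK_*(A_i)=0$ \cite[Section 2.7]{WY}. The $u_i$ define an element $u\in1+C_c(H,D)$. Formula (\ref{reg}), applied to a direct sum of faithful representations, gives $\df(u)\leq1/4$.

The coefficients of $u-1$ lie in a separable invariant subalgebra $D_0\subset D$ with $K_*(D_0)=0$. To get it, enlarge a separable invariant subalgebra so as to kill its countably many $K$-theory classes, and repeat this countably many times. Proposition \ref{MN} gives $K_1(D_0\rtimes_rH)=0$.

Join $u$ linearly to the unitary in its polar decomposition. After stabilization, join this unitary to $1$ through unitaries with scalar part $1$. Along the whole path $\df\leq1/4$. Approximate it by a piecewise linear path with the same endpoints, with finitely supported vertices and with $\df\leq1/2$. This path has some finite radius $R$. Its $i$-th coordinate, for $i\geq R$, contradicts the choice of $(A_i,u_i)$.
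\end{proof}

\subsection{Application to Baum--Connes}

\begin{proof}[Proof of Theorem \ref{tower}]
Choose
$$\rho_n=2\max\big(n,\rho(G_n,2n+1)\big),\qquad R_n=2\max_{i\leq n}\max\big(i,R(G_i,i)\big).$$
Let $A$ be a $G$-$C^*$-algebra, viewed as a $G_n$-$C^*$-algebra for every $n$. Let $T\in C_c(G_n,A)$, and let $\overline T$ be its image in $C_c(G,A)$.

Suppose that $T$ has radius at most $2n$. By condition 1, the compressions of $T$ to balls of radius $\rho(G_n,2n+1)$ are also compressions of $\overline T$. Lemma \ref{local} gives
\begin{equation}\label{up}
\|T\|\leq2\|\overline T\|.
\end{equation}
Suppose now that $T$ has radius at most $R_n$. The compression of $\overline T$ to any ball is a compression of the image of $T$ in $C_c(G_m,A)$, for all large $m$. The sequence $R_m$ is non-decreasing, so condition 2 gives
\begin{equation}\label{down}
\|\overline T\|\leq\prod_{m\geq n}(1+2^{-m-2})\,\|T\|\leq e^{1/2}\|T\|.
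\end{equation}

Assume that $K_*(A)=0$. Every class of $K_1(A\rtimes_rG)$ is represented by some $u\in1+C_c(G,A\otimes\KK)$ with $\df(u)\leq1/8$. Let $n$ be at least the radius of $u$. Then $u$ has a unique lift $\tilde u$ to $G_n$ of radius at most $n$, and $\df(\tilde u)\leq1/4$ by (\ref{up}).

Lemma \ref{uniform} provides a path $(u_\theta)$ from $\tilde u\oplus1$ to $1$. The elements $u_\theta^*u_\theta-1$ and $u_\theta u_\theta^*-1$ have radius at most $R_n$ and norm at most $1/2$. By (\ref{down}), $\df(\overline{u_\theta})\leq e^{1/2}/2<1$. So $(\overline{u_\theta})$ is a path of invertible elements and $[u]=0$.

Thus $K_1(A\rtimes_rG)=0$. Replacing $A$ by its suspension gives $K_0(A\rtimes_rG)=0$. The group $G$ is torsion-free, being a limit of torsion-free groups. By Proposition \ref{MN}, it satisfies the conjecture with coefficients.

Finally take $A=\ell^\infty(G,\mathcal L(\mathcal H))$. A bounded operator on $\ell^2(G,\mathcal H)$ of propagation at most $n$ is of the form $\overline T$, with $T\in C_c(G_n,A)$ of radius at most $n$. By (\ref{down}) and Lemma \ref{local}, its norm is at most $4$ times the supremum of the norms of its compressions to balls of radius $\rho_n$. This is the operator norm localization property, which is equivalent to property A \cite{Sak}.
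\end{proof}

\section{Groups with strong property (T)}

\subsection{Definitions and statement of the main theorem}\label{graphs}

Let $F$ be the free group on $a,b,c$. To every sufficiently large integer $q$ we attach an integer $k=k(q)$ and a finite labelled graph $\Theta(q)$ with three components.

Let $\Delta=(V,E)$ be a $q$-regular graph of girth at least $100$ with as few vertices as possible. By the bounds of Moore and of Erd\H os and Sachs \cite{ES},
$$(q-1)^{49}\leq|V|\leq q^{100}.$$
The diameter of $\Delta$ is at most $100$. Indeed, if two vertices were farther apart, we could delete them and join their neighbours by a perfect matching. This would give a smaller $q$-regular graph of girth at least $100$.

Orient the edges of $\Delta$ arbitrarily. Take three copies $\Delta_a,\Delta_b,\Delta_c$ of it. Two distinct edges are called \emph{adjacent} if they share a vertex.

\begin{Lemma}\label{colours}
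For large $q$, the edges of $\Delta_a\sqcup\Delta_b\sqcup\Delta_c$ can be coloured so that:
\begin{enumerate}
\item adjacent edges have different colours, and any two colours occur on at most one pair of adjacent edges;
\item there is a set $\Omega$ of at least $q|V|/8$ colours, each occurring exactly twice in each $\Delta_x$, and every other colour occurs only once.
\end{enumerate}
Moreover, for each $x\in\{a,b,c\}$ and $\omega\in\Omega$, one of the two edges of colour $\omega$ in $\Delta_x$ can be called positive and the other negative, so that the following holds. Define a matrix $M_x$ indexed by $V$ by putting $M_x(y,z)=\pm1$ if there is a positive, respectively negative, edge from $y$ to $z$ in $\Delta_x$, and $M_x(y,z)=0$ otherwise. Then $\|M_x\|\leq q^{2/3}$.
\end{Lemma}

\begin{proof}
We introduce the colours of $\Omega$ one at a time, and choose the six edges of each colour one at a time. We keep condition 1, and we also keep edges of the same colour at distance at least $2$.

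When choosing an edge for the colour $\omega$, we avoid the edges at distance at most $1$ from those already coloured $\omega$. We also avoid the edges adjacent to an edge whose colour is already adjacent to $\omega$. This excludes at most $10q^2+120q^2$ edges. The new edge cannot be adjacent to two edges of one colour, because those are at distance at least $2$. So both requirements are preserved.

We can continue until at most $132q^2$ edges are left in each copy. At that point $|\Omega|\geq|E|/4=q|V|/8$. Give each remaining edge a new colour of its own. Condition 1 still holds.

Now fix $x$ and choose the signs independently at random. Then $M_x=\sum_\omega\varepsilon_\omega N_\omega$, where the $\varepsilon_\omega$ are independent signs and $N_\omega$ is the difference of two matrix units lying in distinct rows and distinct columns. Both $\sum N_\omega N_\omega^*$ and $\sum N_\omega^*N_\omega$ are diagonal with entries at most $q$. By the inequality for matrix Rademacher series \cite{Tro}, the probability that $\|M_x\|\geq q^{2/3}$ is at most $2|V|\exp(-q^{1/3}/2)$. This is less than $1$ for large $q$.
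\end{proof}

Put $k=\lceil\log_2(3|E|)\rceil$. Then $k\to\infty$ with $q$, and $2^k\leq q^{103}$. Assign to the colours $\omega$ distinct positive words $v_\omega$ of length $k$ in $a,b$, and put
$$\beta_\omega=c^kv_\omega c^k,\qquad w_\omega=v_\omega\beta_\omega v_\omega.$$
For an edge $e$ of colour $\omega$ in $\Delta_x$, put $v_e=xv_\omega$ if $e$ is negative, and $v_e=v_\omega$ otherwise.

We obtain $\Theta(q)$ from $\Delta_a\sqcup\Delta_b\sqcup\Delta_c$ as follows.
\begin{itemize}
\item Replace each vertex $y$ by a tree $Y_y$, with root $1$. It is the subtree of the Cayley graph of $F$ spanned by $1$, by the words $v_e$ for the edges $e$ leaving $y$, and by the words $v_\omega^{-1}$ for the colours $\omega$ of the edges entering $y$.
\item Replace each edge $e$ of colour $\omega$ from $y$ to $z$ by a path labelled $\beta_\omega$, going from the vertex $v_e$ of $Y_y$ to the vertex $v_\omega^{-1}$ of $Y_z$. We call this path a \emph{bar}.
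\end{itemize}
The path from the root of $Y_y$ to the root of $Y_z$ through this bar is labelled $xw_\omega$ if $e$ is negative, and $w_\omega$ otherwise.

Distinct bars are attached at distinct vertices, since adjacent edges have different colours. The only possible edge labelled $c$ in a tree joins $1$ to $c$, and no bar is attached there. So the labelling is reduced. Bars have length $3k$ and trees have diameter at most $2k+2$. Every simple cycle crosses at least $100$ bars, so its length is at least $300k$.

Now let $q_1,q_2,\dots$ be large integers such that the sequence $k_n=k(q_n)$ is strictly increasing, with $k_1\geq4$. Put $\Theta_n=\Theta(q_n)$ and
$$G_0=F,\qquad G_n=G(\Theta_1\sqcup\dots\sqcup\Theta_n),\qquad G=G\Big(\bigsqcup_{n\geq1}\Theta_n\Big).$$

\begin{Lemma}\label{pieces}
In $\bigsqcup_n\Theta_n$, every piece contained in $\Theta_n$ has length at most $14k_n$. In particular this graph satisfies $C'(1/20)$.
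\end{Lemma}

\begin{proof}
Write $k=k_n$. Let $p$ be a path without backtracking in $\Theta_n$, of length greater than $14k$. Since $14k\geq3\cdot3k+2(2k+2)$, it crosses two consecutive bars, together with one further edge at each end of each of them. These further edges are labelled $a$ or $b$. Let $p'$ be a path with the same label as $p$.

A maximal run of letters $c^{\pm1}$ in the interior of a path has length $1$, or is one of the two ends of a bar. In a bar of $\Theta_m$ these ends have length $k_m$. So $p'$ lies in $\Theta_n$.

Consider a place where $p'$ reads $c^kv_\omega c^k$, or its inverse, between two letters different from $c^{\pm1}$. There, either $p'$ crosses a bar, or it goes through a tree from the end of an entering bar to the beginning of a leaving bar. In the second case it passes through the root, so it reads at least $2k$ letters in the tree. This is impossible since $v_\omega$ has length $k$.

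Hence $p'$ crosses two consecutive bars at the same moments as $p$, with the same colours and orientations. By condition 1 of Lemma \ref{colours}, these are the same bars. The labelling is reduced, so $p'=p$, and $p$ is not a piece. The last assertion follows from $14k<300k/20$.
\end{proof}

By (F1), the groups $G_n$ are torsion-free and hyperbolic. Their limit $G$ is torsion-free, and it is infinite by (F2). We also have:
\begin{equation}\label{dehn}
\text{a word of length at most $150k_{n+1}$ which is trivial in $G$ is trivial in $G_n$.}
\end{equation}
Indeed, we may assume that the word is cyclically reduced and non-empty. By (F3) and (F4), it then contains, cyclically, more than half of the label of a simple cycle. This cycle has length less than $300k_{n+1}$, so it lies in $\Theta_i$ for some $i\leq n$. We can therefore shorten the word using a relation of $G_n$, and we conclude by induction.

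We shall prove the following more precise form of Theorem \ref{main}.

\begin{Theo}\label{precise}
For every sequence $(q_n)$ as above, $G$ has strong property (T). If each $q_{n+1}$ is large enough in terms of $G_0,\dots,G_n$ and $\Theta_1,\dots,\Theta_n$, then $G$ also satisfies the Baum--Connes conjecture with coefficients and has property A.
\end{Theo}

\subsection{The Kazhdan projection}

Fix $n$, and write $q,k,V,\Omega,M_x$ for the data defining $\Theta_n$. Consider the probability measure
$$m_n=\frac1{|\Omega|}\sum_{\omega\in\Omega}w_\omega\in\CC G.$$

\begin{Pro}\label{average}
For every representation $\pi$ of $G$ by bounded operators on a Hilbert space, and every $x\in\{a,b,c\}$,
$$\|\pi((1-x)m_n)\|\leq8\cdot2^{-k/309}\max_{|g|\leq600k}\|\pi(g)\|^2.$$
\end{Pro}

\begin{proof}
Map the component of $\Theta_n$ built from $\Delta_x$ to the Cayley graph of $G$, sending one of the roots to $1$. Let $\varphi(y)\in G$ be the image of the root of $Y_y$. The diameter of $\Delta$ is at most $100$, so $|\varphi(y)|\leq100(5k+1)\leq600k$.

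For an edge of colour $\omega\in\Omega$ from $y$ to $z$, the element $\varphi(y)^{-1}\varphi(z)$ is $w_\omega$ if the edge is positive, and $xw_\omega$ if it is negative. Hence
$$(1-x)m_n=\frac1{|\Omega|}\sum_{y,z\in V}M_x(y,z)\,\varphi(y)^{-1}\varphi(z).$$
Let $\Lambda$ be the maximum of $\|\pi(g)\|$ for $|g|\leq600k$. For unit vectors $\xi,\eta$ we have
$$\Big|\sum_{y,z}M_x(y,z)\big\langle\pi(\varphi(z))\xi,\pi(\varphi(y)^{-1})^*\eta\big\rangle\Big|\leq\|M_x\|\,|V|\,\Lambda^2.$$
Finally $\|M_x\|\,|V|/|\Omega|\leq8q^{-1/3}\leq8\cdot2^{-k/309}$.
\end{proof}

\begin{Pro}\label{strongT}
The group $G$ has strong property (T).
\end{Pro}

\begin{proof}
Put $s=10^{-6}$ and fix $C$. Let $\pi\in\mathcal R_{s,C}$ act on $\mathcal H$. For $\xi\in\mathcal H$, put
$$D(\xi)=\max_{x\in\{a,b,c\}}\|\pi(x)\xi-\xi\|.$$
Writing $g$ as a product of generators and their inverses gives
\begin{equation}\label{cocycle}
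\|\pi(g)\xi-\xi\|\leq C^2e^s\,|g|\,e^{s|g|}D(\xi).
\end{equation}
If $D(\xi)\neq0$, define a representation $\pi'$ on $\mathcal H\oplus\CC$ by
$$\pi'(g)(\eta,t)=\Big(\pi(g)\eta+t\,\frac{\pi(g)\xi-\xi}{D(\xi)},\ t\Big).$$
By (\ref{cocycle}), $\|\pi'(g)\|\leq C'(1+|g|)e^{s|g|}$, where $C'$ depends only on $C$. If the coefficients of $f\in\CC G$ have sum zero, then $\pi'(f)(0,1)=(\pi(f)\xi/D(\xi),0)$. So Proposition \ref{average}, applied to $\pi'$, gives
$$D(\pi(m_n)\xi)\leq8C'^2(1+600k_n)^2\,e^{1200sk_n}\,2^{-k_n/309}\,D(\xi).$$
Since $1200s<(\log2)/309$, we can fix $n$, depending only on $C$, such that
$$D(\pi(m_n)\xi)\leq D(\xi)/2\qquad\text{for all $\pi\in\mathcal R_{s,C}$ and all $\xi$.}$$
This also holds when $D(\xi)=0$.

By (\ref{cocycle}) again, $\|\pi(m_n)^{j+1}\xi-\pi(m_n)^j\xi\|\leq C''2^{-j}\|\xi\|$, with $C''$ independent of $\pi$, $\xi$ and $j$. So the powers $m_n^j$ converge in $\mathcal C_{s,C}(G)$ to an element $p_0$, and the image of $\pi(p_0)$ consists of invariant vectors.

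Put $p=p_0p_0^*$. It is real and self-adjoint, and the image of $\pi(p)$ consists of invariant vectors. As $p$ is a limit of probability measures, $\pi(p)$ fixes every invariant vector. Therefore $\pi(p)$ is a projection onto the invariant vectors for every $\pi\in\mathcal R_{s,C}$, and $p^2=p$.
\end{proof}

\subsection{Comparison of the reduced norms}

In this subsection $\Theta_1,\dots,\Theta_n$ are fixed and $k=k_{n+1}$ is large. Let $X$ be the Cayley graph of $G_{n+1}$. It is covered by the Cayley graph $X'$ of $G_n$. We say that a connected subgraph of $X$ \emph{lifts} if the label of every closed path in it is trivial in $G_n$.

\begin{Pro}\label{cut}
There is an integer $K$, depending only on $\Theta_1,\dots,\Theta_n$, with the following property. For every integer $r\geq1$, if $k$ is large enough, then $G_{n+1}$ can be partitioned into $K$ sets $Y$ such that every component of the subgraph induced on the $r$-neighbourhood of $Y$ lifts.
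\end{Pro}

It is essential that $K$ depends neither on $r$ nor on $k$.

\begin{proof}
Choose an integer $\delta\geq1$ which bounds the lengths of the simple cycles of $\Theta_1,\dots,\Theta_n$, and such that the geodesic triangles of $X'$ are $\delta$-slim. Put $h=100r\delta$, and assume that $k\geq20h\delta$.

By (\ref{dehn}), closed paths of length at most $150k$ in $X$ lift to closed paths of $X'$. In particular, every connected subgraph of a ball of radius $4h$ lifts.

Call a relator, or a face, \emph{large} if it comes from $\Theta_{n+1}$, and \emph{small} otherwise. In the ladders of Lemma \ref{bigon}, the sides of a large face have length at least $120k$. A small face has perimeter at most $\delta$.

The \emph{level} of a point of $X$ is its distance to $1$. For a geodesic $\gamma$ issued from $1$, we write $\gamma(\tau)$ for its point of level $\tau$. Let $\gamma,\gamma'$ be geodesics from $1$ to two neighbouring vertices. Extend one of them along the edge joining these vertices, or extend both to its midpoint. We get two geodesics with a common endpoint, so we may speak of the ladder of $\gamma$ and $\gamma'$.

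The vertices of level less than $3h$ form one set of our partition. Its $r$-neighbourhood lies in a ball of radius $4h$, so it lifts. The other vertices are divided into the annuli
$$A_t=\{v:\ t\leq|v|<t+10r\},\qquad t=3h,\ 3h+10r,\ 3h+20r,\ \dots$$
We treat the annuli of even rank and those of odd rank separately. Annuli of the same parity are more than $2r+1$ apart, so it is enough to partition one annulus $A_t$ into a number of sets depending only on $\delta$.

Call $v\in A_t$ \emph{special} if there are geodesics $\gamma,\gamma'$ from $1$ to two neighbouring vertices of the ball $B(v,3r)$ such that
\begin{equation}\label{split}
d\big(\gamma(t-2h),\gamma'(t-2h)\big)>2\delta.
\end{equation}
Call a large relator $\Gamma$ \emph{deep} if $d(1,\Gamma)\leq t-100k$. By Lemmas \ref{gate} and \ref{pieces}, a geodesic issued from $1$ which meets a deep relator first does so at a level at most $t-86k$. By convexity we get:
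\begin{itemize}
\item[($*$)] if a geodesic issued from $1$ meets a deep relator at a level $\tau\geq t-86k$, then it lies in this relator at all the levels in $[t-86k,\tau]$.
\end{itemize}

\medskip\noindent\emph{Step 1. Two deep relators $\Gamma,\Gamma'$ which contain vertices $z,z'$ of level $t-2h$, with $d(z,z')\leq7h$, are equal.}

Take a path $z=y_0,y_1,\dots,y_m=z'$ with $m\leq7h$, and geodesics $\gamma_i$ from $1$ to $y_i$. We show by induction that $\gamma_i$ meets $\Gamma$ at a level at least $t-2h-2i\delta$. This number is at least $t-k$. The case $i=0$ is clear.

Suppose that $\gamma_i$ meets $\Gamma$ at a level $\tau\geq t-k$. Consider the point $\gamma_i(\tau-\delta)$ in the ladder of $\gamma_i$ and $\gamma_{i+1}$. It belongs to $\Gamma$ by ($*$). If it lies on $\gamma_{i+1}$, we are done. Otherwise it lies on the side of a face $\Pi$.

If $\Pi$ were small, this side would lie in $\Gamma$ by ($*$). It would then be a piece of length at least $2/5$ of the perimeter of $\Pi$, which is impossible. So $\Pi$ is large.

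Its side on $\gamma_i$ has length at least $120k$ and ends at a level at most $t+k$. Hence it contains the levels $[t-86k,t-2k]$, where $\gamma_i$ lies in $\Gamma$. This arc is too long to be a piece, so $\Pi$ belongs to $\Gamma$.

There is no room for another large face above $\Pi$. So the upper rung of $\Pi$, if there is one, has length at most $\delta$. The side of $\Pi$ on $\gamma_{i+1}$ therefore reaches a level at least $\tau-2\delta$. This completes the induction.

By ($*$), the geodesic $\gamma_m$ lies in both $\Gamma$ and $\Gamma'$ at all the levels in $[t-86k,t-k]$. This arc is too long to be a piece, so $\Gamma=\Gamma'$.

\medskip\noindent\emph{Step 2. The vertices which are not special.}

Colour the vertices of $X$ so that distinct vertices at distance at most $4\delta$ have different colours. As $X$ has degree at most $6$, this can be done with $K_0=6^{4\delta+1}$ colours. For each non-special $v\in A_t$, choose a geodesic $\gamma_v$ from $1$ to $v$, and put $f(v)=\gamma_v(t-h)$. Partition these vertices $v$ according to the colour of $f(v)$.

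Let $v\neq v'$ belong to the same class, with $d(v,v')\leq2r+1$. Choose geodesics from $1$ to the successive vertices of a geodesic $[v,v']$, starting with $\gamma_v$ and ending with $\gamma_{v'}$. As $v$ is not special, no two consecutive ones satisfy (\ref{split}). Hence
$$d\big(\gamma_v(t-2h),\gamma_{v'}(t-2h)\big)\leq6r\delta.$$
These two points and $v,v'$ are the corners of a geodesic quadrilateral of perimeter at most $5h$. It lifts to $X'$, so it is $2\delta$-slim.

Comparing levels shows that $f(v)$ is at distance greater than $2\delta$ from the two short sides. So $f(v)$ is within $2\delta$ of $\gamma_{v'}$, and hence within $4\delta$ of $f(v')$. These two vertices have the same colour, so $f(v)=f(v')$.

It follows that each component of the $r$-neighbourhood of a class lies in a ball of radius $2h$. It therefore lifts.

\medskip\noindent\emph{Step 3. The special vertices.}

We put all of them in one class. Let $v$ be special, with $\gamma,\gamma'$ as in (\ref{split}). The point $z_v=\gamma(t-2h)$ is not on $\gamma'$, and it is not on a small face of their ladder. So it is on a large face. The side of this face on $\gamma$ has length at least $120k$ and ends below the level $t+k$. Its relator $\Gamma_v$ is therefore deep. Moreover $d(v,z_v)\leq3h$.

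By Step 1, $\Gamma_v=\Gamma_{v'}$ whenever $v,v'$ are special and $d(v,v')\leq2r+1$. Let $Z$ be a component of the $r$-neighbourhood of the special vertices of $A_t$. Then there is a single deep relator $\Gamma$ such that every vertex $y$ of $Z$ is within $4h$ of some vertex $z(y)\in\Gamma$ of level $t-2h$.

Consider a closed path $y_0,y_1,\dots,y_m=y_0$ in $Z$. Join each $z(y_i)$ to $z(y_{i+1})$ by a geodesic. This geodesic lies in $\Gamma$ and has length at most $8h+1$. We obtain a closed path $\sigma$ in $\Gamma$, all of whose levels lie in $[t-7h,t+3h]$. The quadrilaterals with corners $y_i,y_{i+1},z(y_{i+1}),z(y_i)$ have perimeter at most $16h+2$, so they lift. Hence the label of our closed path is conjugate in $G_n$ to the label of $\sigma$.

We claim that $\sigma$ crosses no bar of $\Gamma$ from one end to the other. Suppose that it does. By ($*$), each interior vertex of this bar has a neighbour of lower level in $\Gamma$, and this neighbour is on the bar. Start from a vertex in the middle of the bar and move repeatedly to a lower neighbour. We reach an end of the bar, and the level has dropped by at least $3k/2-1>10h$. This contradicts the bound on the levels of $\sigma$.

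Since $\Gamma$ consists of trees joined by bars, $\sigma$ is null-homotopic in $\Gamma$. Its label is then trivial in $F$. So $Z$ lifts.

\medskip
We have used $K=2(K_0+1)+1$ sets in all.
\end{proof}

\begin{Pro}\label{norms}
Let $R\geq1$ and $\varepsilon>0$. If $k_{n+1}$ is large enough, then
$$\|\overline T\|_{A\rtimes_rG_{n+1}}\leq(1+\varepsilon)\|T\|_{A\rtimes_rG_n}$$
for every $G_{n+1}$-$C^*$-algebra $A$ and every $T\in C_c(G_n,A)$ of radius at most $R$.
\end{Pro}

\begin{proof}
Choose $m$ with $K^{1/2m}\leq1+\varepsilon$, and apply Proposition \ref{cut} with $r=2mR$. The element $S=(T^*T)^m$ has radius at most $r$.

Let $Y$ be one of the $K$ sets. The operator $\chi_Y\overline S$ is the orthogonal sum of the operators $\chi_{Y\cap Z}\overline S\chi_Z$, where $Z$ runs over the components of the $r$-neighbourhood of $Y$. Since $Z$ lifts, the covering $X'\to X$ has a section $\iota:Z\to X'$. For $y\in Y\cap Z$ and $g\in G_n$ with $|g|\leq r$, we have $\iota(y\overline g)=\iota(y)g$. Also $\alpha_{\iota(y)}=\alpha_y$.

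By (\ref{reg}), the section $\iota$ identifies $\chi_{Y\cap Z}\overline S\chi_Z$ with $\chi_{\iota(Y\cap Z)}S\chi_{\iota(Z)}$. Thus $\|\chi_Y\overline S\|\leq\|S\|$. Summing over the sets $Y$ gives
$$\|\overline T\|^{2m}=\|\overline S\|\leq K\|S\|=K\|T\|^{2m}.\qedhere$$
\end{proof}

\subsection{Proof of Theorems \ref{precise} and \ref{main}}

Strong property (T) is Proposition \ref{strongT}.

Each $G_n$ is torsion-free and hyperbolic. So it has finite asymptotic dimension \cite{Roe}, and it satisfies the Baum--Connes conjecture with coefficients by Lafforgue's theorem \cite{Laf12}. Once $\Theta_1,\dots,\Theta_n$ are chosen, the integers $\rho_n$ and $R_n$ of Theorem \ref{tower} are determined.

Take $q_{n+1}$ so large that $150k_{n+1}\geq2\rho_n$, and that Proposition \ref{norms} applies with $R=R_n$ and $\varepsilon=2^{-n-2}$. Condition 1 of Theorem \ref{tower} then follows from (\ref{dehn}), whatever the later choices are. Condition 2 is the conclusion of Proposition \ref{norms}. This proves Theorem \ref{precise}.

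It remains to count the groups. At each step, take one admissible value $q$ for $q_{n+1}$, and let $w$ be the label of a simple cycle of $\Theta(q)$. The word $w$ is not trivial in $G_n$. Otherwise, by (F3) and (F4), it would contain cyclically more than half of the label of a simple cycle of some $\Theta_i$ with $i\leq n$, contrary to Lemma \ref{pieces}.

Take a second admissible value $q'$ with $150k(q')\geq|w|$. Then $w$ is trivial in every limit group obtained from the choice $q$. By (\ref{dehn}), it is non-trivial in every limit group obtained from the choice $q'$. Making one of these two choices at each step gives continuum many distinct kernels $\ker(F\to G)$. A countable group is a quotient of $F$ in only countably many ways, so we obtain continuum many isomorphism classes. This completes the proof of Theorem \ref{main}.\qed

\begin{thebibliography}{CTWY08}

\bibitem[AF26]{AF} V.~Alekseev and M.~Finn-Sell, \emph{Controlled analytic properties and the Baum--Connes conjecture}, arXiv:2611.36244.

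\bibitem[BCH94]{BCH} P.~Baum, A.~Connes and N.~Higson, \emph{Classifying space for proper actions and $K$-theory of group $C^*$-algebras}, Contemp. Math. \textbf{167} (1994), 240--291.

\bibitem[BL06]{BL} Y.~Bilu and N.~Linial, \emph{Lifts, discrepancy and nearly optimal spectral gap}, Combinatorica \textbf{26} (2006), 495--519.

\bibitem[CTWY08]{CTWY} X.~Chen, R.~Tessera, X.~Wang and G.~Yu, \emph{Metric sparsification and operator norm localization}, Adv. Math. \textbf{218} (2008), 1496--1511.

\bibitem[dlS19a]{dlSloc} M.~de la Salle, \emph{A local characterization of Kazhdan projections and applications}, Comment. Math. Helv. \textbf{94} (2019), 623--660.

\bibitem[dlS19b]{dlS19} M.~de la Salle, \emph{Strong property (T) for higher-rank lattices}, Acta Math. \textbf{223} (2019), 151--193.

\bibitem[ES63]{ES} P.~Erd\H os and H.~Sachs, \emph{Regul\"are Graphen gegebener Taillenweite mit minimaler Knotenzahl}, Wiss. Z. Martin-Luther-Univ. Halle-Wittenberg Math.-Natur. Reihe \textbf{12} (1963), 251--257.

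\bibitem[FS19]{FS} M.~Finn-Sell, \emph{Controlled analytic properties and the quantitative Baum--Connes conjecture}, preprint, 2019.

\bibitem[GA08]{GA} M.~P. Gomez Aparicio, \emph{Repr\'esentations non unitaires, morphisme de Baum--Connes et compl\'etions inconditionnelles}, arXiv:0804.4454.

\bibitem[GJV19]{GJV} M.~P. Gomez Aparicio, P.~Julg and A.~Valette, \emph{The Baum--Connes conjecture: an extended survey}, arXiv:1905.10081.

\bibitem[Gro03]{Gro} M.~Gromov, \emph{Random walk in random groups}, Geom. Funct. Anal. \textbf{13} (2003), 73--146.

\bibitem[Gru15]{Gru} D.~Gruber, \emph{Groups with graphical $C(6)$ and $C(7)$ small cancellation presentations}, Trans. Amer. Math. Soc. \textbf{367} (2015), 2051--2078.

\bibitem[GS18]{GS} D.~Gruber and A.~Sisto, \emph{Infinitely presented graphical small cancellation groups are acylindrically hyperbolic}, Ann. Inst. Fourier \textbf{68} (2018), 2501--2552.

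\bibitem[HK01]{HK} N.~Higson and G.~Kasparov, \emph{$E$-theory and $KK$-theory for groups which act properly and isometrically on Hilbert space}, Invent. Math. \textbf{144} (2001), 23--74.

\bibitem[HLS02]{HLS} N.~Higson, V.~Lafforgue and G.~Skandalis, \emph{Counterexamples to the Baum--Connes conjecture}, Geom. Funct. Anal. \textbf{12} (2002), 330--354.

\bibitem[Laf02]{Laf02} V.~Lafforgue, \emph{$K$-th\'eorie bivariante pour les alg\`ebres de Banach et conjecture de Baum--Connes}, Invent. Math. \textbf{149} (2002), 1--95.

\bibitem[Laf08]{Laf08} V.~Lafforgue, \emph{Un renforcement de la propri\'et\'e (T)}, Duke Math. J. \textbf{143} (2008), 559--602.

\bibitem[Laf10]{Laf10} V.~Lafforgue, \emph{Propri\'et\'e (T) renforc\'ee et conjecture de Baum--Connes}, Quanta of Maths, Clay Math. Proc. \textbf{11} (2010), 323--345.

\bibitem[Laf12]{Laf12} V.~Lafforgue, \emph{La conjecture de Baum--Connes \`a coefficients pour les groupes hyperboliques}, J. Noncommut. Geom. \textbf{6} (2012), 1--197.

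\bibitem[Laj23]{Laj} H.~Lajoinie-Dodel, \emph{Strong property (T) and relatively hyperbolic groups}, arXiv:2312.14296.

\bibitem[MW02]{MW} J.~McCammond and D.~Wise, \emph{Fans and ladders in small cancellation theory}, Proc. London Math. Soc. \textbf{84} (2002), 599--644.

\bibitem[MN06]{MN} R.~Meyer and R.~Nest, \emph{The Baum--Connes conjecture via localisation of categories}, Topology \textbf{45} (2006), 209--259.

\bibitem[NP25]{NP} S.~Nishikawa and N.~Petrosyan, \emph{Dehn fillings, equivariant homology, and the Baum--Connes conjecture}, arXiv:2509.15070.

\bibitem[OW07]{OW} Y.~Ollivier and D.~Wise, \emph{Kazhdan groups with infinite outer automorphism group}, Trans. Amer. Math. Soc. \textbf{359} (2007), 1959--1976.

\bibitem[OAI26]{OAI} OpenAI, \emph{An irrational-trace counterexample to reduced Baum--Connes}, preprint, September 2026.

\bibitem[OY15]{OY} H.~Oyono-Oyono and G.~Yu, \emph{On quantitative operator $K$-theory}, Ann. Inst. Fourier \textbf{65} (2015), 605--674.

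\bibitem[Roe05]{Roe} J.~Roe, \emph{Hyperbolic groups have finite asymptotic dimension}, Proc. Amer. Math. Soc. \textbf{133} (2005), 2489--2490.

\bibitem[Sak14]{Sak} H.~Sako, \emph{Property A and the operator norm localization property for discrete metric spaces}, J. Reine Angew. Math. \textbf{690} (2014), 207--216.

\bibitem[Sle19]{Sle} L.~Sledd, \emph{Assouad--Nagata dimension of finitely generated $C'(1/6)$ groups}, preprint, 2019.

\bibitem[Tro12]{Tro} J.~Tropp, \emph{User-friendly tail bounds for sums of random matrices}, Found. Comput. Math. \textbf{12} (2012), 389--434.

\bibitem[WY20]{WY} R.~Willett and G.~Yu, \emph{Higher index theory}, Cambridge Studies in Advanced Mathematics, vol.~189, Cambridge University Press, 2020.

\end{thebibliography}

\end{document}
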